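\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\origin}{\mathfrak{o}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title[The blow-up rate of rotationally symmetric Ricci flow]{The blow-up rate of rotationally symmetric Ricci flow on $\R^{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Ricci flow on $\R^{n+1}$, $n\geq2$, from a complete metric $ds^2+\phi_0(s)^2\hat g$ with bounded curvature and $\phi_0'\geq0$. If $\phi_0$ is unbounded, we show that the flow is immortal. If $\phi_0\to r<\infty$, we show that it becomes singular exactly at $T=r^2/(2(n-1))$, and that its blow-ups at the origin converge to the Bryant soliton along every sequence of times. Our main result gives the blow-up rate, with its leading constant, for every such initial metric, in terms of the solution of the one-dimensional heat equation with initial value $\phi_0^2$. The slowest possible rate is $T(T-t)^{-2}|\log(T-t)|^{-1}$, and it is attained by Perelman's standard solution.
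\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g(t))_{0\leq t<T}$ be a maximal solution of the Ricci flow
\[
\partial_t g=-2\operatorname{Ric}_{g(t)},\qquad g(0)=g_0 .
\]
If $T<\infty$, the singularity is called \emph{Type-I} when $(T-t)\sup_M|\Rm|$ stays bounded and \emph{Type-II} otherwise \cite{formation}. In the second case scaling does not dictate the growth of the curvature, and finding the rate is a separate problem from finding the singularity model.

For rotationally symmetric flows, rates have been computed on specially constructed families. Angenent, Isenberg and Knopf \cite{AIK} built solutions on $S^{n+1}$ with rate $(T-t)^{-2+2/k}$, $k\geq3$, and Buttsworth, Hallgren and Zhang \cite{BHZ} proved the upper bound $C(T-t)^{-2}$ on closed manifolds. On $\R^{n+1}$, Wu \cite{wu} obtained each rate $(T-t)^{-\gamma}$, $\gamma\geq2$, up to constant factors, for initial data lying between suitable barriers. General initial data were treated by Di Giovanni \cite{DG}. He proved that a rotationally symmetric metric on $\R^{n+1}$ with bounded curvature, no minimal hyperspheres and an asymptotically cylindrical end develops a Type-II singularity, and that some sequence of blow-ups converges to the Bryant soliton. His argument does not give a rate.

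We determine the rate for all of these metrics. Let $\hat g$ be the unit round metric on $S^n$, $n\geq2$, and let $\origin$ be the origin of $\R^{n+1}$. We call a smooth metric $g_0=ds^2+\phi_0(s)^2\hat g$ on $\R^{n+1}$ \emph{admissible} if it is complete, has bounded curvature and satisfies $\phi_0'\geq0$. We then put
\[
r=\lim_{s\to\infty}\phi_0(s)\in(0,\infty].
\]
The absence of minimal hyperspheres is the condition $\phi_0'>0$. We write $a\sim b$ when $a/b\to1$.

\begin{theorem}\label{main}
Let $(\R^{n+1},g(t))_{0\leq t<T}$ be the maximal Ricci flow starting at an admissible metric with $r<\infty$.
\begin{itemize}
\item[(i)] $T=r^2/(2(n-1))$.
\item[(ii)] As $t_0\nearrow T$, the flows $R(\origin,t_0)\,g\big(t_0+t/R(\origin,t_0)\big)$, $t\leq0$, based at $\origin$, converge to the Bryant soliton in the Cheeger--Gromov sense, and $\sup R(\cdot,t_0)\sim R(\origin,t_0)$.
\item[(iii)] For $0<t<T$ let $X(t)$ be the unique real number such that
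\begin{equation}\label{defX}
\frac1{\sqrt{4\pi t}}\int_0^\infty e^{-(X(t)-s)^2/4t}\,\phi_0(s)^2\,ds=2(n-1)t .
\end{equation}
Then $R(\origin,t)\sim\dot X(t)^2$ as $t\nearrow T$.
\end{itemize}
\end{theorem}

Part (iii) is the main result. It assumes nothing about the sign of the curvature, or about how fast or how regularly $\phi_0$ approaches $r$. The inequality $T\leq r^2/(2(n-1))$ is in \cite{DG}, and equality was known for nonnegative curvature \cite{chenzhu}. Convergence at the origin along every sequence of times was proved in \cite{DG} for standard solutions whose radial sectional curvature is at most the spherical one; see also \cite{ding} in dimension three.

The argument for (i) also settles the case of unbounded radius.

\begin{theorem}\label{immortal}
The Ricci flow starting at an admissible metric with $r=\infty$ is immortal.
\end{theorem}

For metrics without minimal hyperspheres this was known under asymptotic flatness \cite{OW} and, more generally, when the curvature decays at infinity \cite{DG}. Bahuaud and Woolgar \cite{BW} treated a class of asymptotically hyperbolic metrics. Hsiao \cite{hsiao} obtained immortal solutions when $\inf\phi_0'>0$ and $R\geq0$; unlike us, he does not assume bounded curvature.

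A first consequence of Theorem \ref{main} is a sharp universal lower bound. We use the convention $\log0=-\infty$.

\begin{corollary}\label{lower}
Every flow as in Theorem \ref{main} satisfies
\[
\liminf_{t\nearrow T}\;(T-t)^2\,|\log(T-t)|\;R(\origin,t)\geq T .
\]
This quantity converges to $T$ if and only if $s^{-2}\log(r^2-\phi_0(s)^2)\to-\infty$ as $s\to\infty$.
\end{corollary}

Perelman's standard solution \cite{perelman} starts at a nonnegatively curved metric on $\R^3$ which, outside a compact set, is the round cylinder of scalar curvature one. It is admissible, with $T=1$, and its rate turns out to be slower than all those in \cite{wu}.

\begin{corollary}\label{standard}
Perelman's standard solution satisfies
\[
\sup R(\cdot,t)\sim R(\origin,t)\sim\frac1{(1-t)^2\,|\log(1-t)|}\qquad\text{as }t\nearrow1 .
\]
\end{corollary}

When the initial metric has a regular tail, \eqref{defX} can be solved asymptotically.

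\begin{corollary}\label{explicit}
Let $g(t)$ be as in Theorem \ref{main}.
\begin{itemize}
\item[(i)] If $\log(r^2-\phi_0(s)^2)\sim-s^2/4b$ with $b>0$, then
\[
R(\origin,t)\sim\frac{T+b}{(T-t)^2|\log(T-t)|}.
\]
\item[(ii)] If $\phi_0'>0$ for large $s$ and $(\log(\phi_0\phi_0'))''\to0$, then $R(\origin,t)\sim\dot Y(t)^2$, where $\phi_0(Y(t))^2=2(n-1)t$.
\end{itemize}
\end{corollary}

Thus $r^2-\phi_0^2=s^{-a}$ gives the rate $(T-t)^{-2-2/a}$ and $r^2-\phi_0^2=e^{-s}$ gives $(T-t)^{-2}$. These are Wu's exponents, now with exact constants.

Related results are known for other flows. Choi, Daskalopoulos and King \cite{CDK} obtained Type-II rates for the Yamabe flow from a prescribed second order decay of a cylindrical end. Giga, Seki and Umeda \cite{GSU} estimated the final profile of an axisymmetric mean curvature flow from the decay of its initial data. In our proof, the control of the curvature by the radius comes from \cite{AK}, and the use of a lower bound on $\phi_s$ to exclude singularities comes from \cite{DG}. Writing the slope as a function of the radius is a device of \cite{OW,AIK,wu}. Part (ii) of Theorem \ref{main} rests on the classification of ancient solutions in \cite{brendle,LZ}. The new ingredient is the comparison with the heat equation in Section \ref{sec:rate}.

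\subsection*{Outline.} Section \ref{sec:prelim} collects evolution equations and basic estimates. In Section \ref{sec:time} we compute the maximal time, and in Section \ref{sec:tip} we prove convergence to the Bryant soliton. Section \ref{sec:rate} proves the formula for the rate in three steps: we compare $\phi^2$ with a solution of the heat equation, deduce that their slopes agree shortly before the tip arrives, and carry this information to the tip with barriers. The corollaries are proved in Section \ref{sec:cor}.

\section{Preliminaries}\label{sec:prelim}
Let $g_0$ be admissible. By \cite{shi,uniqueness} there is a unique maximal complete solution with bounded curvature on compact subintervals of $[0,T)$. It is rotationally symmetric, and its curvature is unbounded if $T<\infty$. We write
\[
g(t)=\xi(x,t)^2dx^2+\phi(x,t)^2\hat g=ds^2+\phi^2\hat g,\qquad \xi(x,0)=1,
\]
where $s$ is the distance from $\origin$ at time $t$. Time derivatives are taken at fixed $x$ unless we say otherwise. The radial and spherical sectional curvatures are $K=-\phi_{ss}/\phi$ and $L=(1-\phi_s^2)/\phi^2$. Throughout the paper
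\begin{gather*}
m=2(n-1),\qquad q=\phi^2,\qquad p=q_s,\qquad z=\phi_s^2=\frac{p^2}{4q},\\
B=\phi\phi_{ss}=-qK,\qquad A=B+1-z=q(L-K).
\end{gather*}
The letters $C,c$ denote positive constants which may depend on $g_0$.

\subsection{Derived equations.} The Ricci flow is equivalent to
\begin{equation}\label{eq:q}
\xi_t=n\frac{\phi_{ss}}\phi\,\xi,\qquad q_t=2B-m(1-z)=q_{ss}+2(n-2)z-m .
\end{equation}
Differentiating, with $[\partial_t,\partial_s]=-n(\phi_{ss}/\phi)\partial_s$, one finds as in \cite{AK}
\begin{align}
(\phi_s)_t&=(\phi_s)_{ss}+(n-2)\frac{\phi_s}\phi(\phi_s)_s+(n-1)\frac{1-z}q\,\phi_s=\Delta\phi_s+\frac Rn\phi_s,\label{eq:phis}\\
L_t&=L_{ss}+(n+2)\frac{\phi_s}\phi L_s+2K^2+mL^2.\label{eq:L}
\end{align}
In terms of the operator $\LL=\partial_t-\partial_s^2-(n-4)(\phi_s/\phi)\partial_s$ we also have
\begin{align}
\LL q&=4z-m,& q\LL z&=-2B^2+4zB+mz(1-z),\label{eq:z}\\
q\LL A&=-2mzA,& q\LL B&=-2B^2-4(n-2)zB-mz(1-z).\label{eq:A}
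\end{align}

\subsection{Basic estimates.}
\begin{lemma}\label{basic}
We have $\phi_s>0$ for $t>0$, and $z\leq1+Cq$ on $[0,T)$. If $T<\infty$, then $|\Rm|\leq C(1+q^{-1})$ on $[0,T)$.
\end{lemma}
\begin{proof}
We work on a compact time interval, where the curvature is bounded. The function $\phi_s$ grows at most exponentially and equals $1$ at $\origin$. The weak and strong maximum principles for \eqref{eq:phis} give the first claim, as in \cite[Lemma 3.1]{DG}.

The spatial operator in \eqref{eq:L} is the radial Laplacian of the warped product with fibre $S^{n+2}$, which also has bounded curvature. Hence $\inf L$ is nondecreasing, which gives $z\leq1+Cq$.

Finally let $\psi=1+q+mt$, so that $\LL\psi=4z$. The quotient $v=A/\psi$ is bounded, vanishes at $\origin$ and solves
\[
\LL v=2\frac{\psi_s}\psi v_s-\Big(\frac{2mz}q+\frac{4z}\psi\Big)v .
\]
The coefficients are bounded away from $\origin$, since $\phi$ is monotone and $z/q=q^{-1}-L$. The maximum principle yields $|A|\leq C\psi$, with $C$ depending only on $g_0$. As $-C\leq L\leq q^{-1}$ and $K=L-A/q$, the last claim follows.
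\end{proof}

\begin{lemma}\label{infinity}
If $r=\infty$, then $q(x,t)\to\infty$ as $x\to\infty$ for each $t<T$. If $r<\infty$, then $q(x,t)\to r^2-mt$ locally uniformly in $t\in[0,T)$, and $z,B\to0$ locally uniformly in $t\in(0,T)$.
\end{lemma}
\begin{proof}
On compact time intervals $\phi$ is comparable to $\phi_0$, which proves the first claim. If $r<\infty$, then $\phi$, $\phi_s$ and $\phi_{ss}$ are bounded there, and so is $\phi_{sss}$ away from $t=0$ by Shi's estimates. Since $\phi(\cdot,t)$ has a finite limit, interpolation gives $\phi_s,\phi_{ss}\to0$ for $t>0$. Integrating \eqref{eq:q} in time and using dominated convergence, we get $q\to r^2-mt$. Dini's theorem and a second interpolation give the uniformity.
\end{proof}

The next lemma controls the curvature near the origin. Arguments of this type appear in \cite{DG,hsiao}; we give a proof that uses only the maximum principle.

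\begin{lemma}\label{regularity}
For each $c>0$ there is $C=C(n,c)$ with the following property. Let $g(t)$, $0\leq t\leq1$, be a Ricci flow of admissible metrics with bounded curvature. Suppose that $|\Rm|\leq c^{-1}(1+q^{-1})$, and that $\phi_s\geq c$ wherever $\phi\leq c$. Then $|\Rm|\leq C/t$.
\end{lemma}
\begin{proof}
Otherwise there are such flows $g_j$ and points $(x_j,t_j)$ at which $t|\Rm|$ is at least half of its supremum and tends to infinity. Let $Q_j=|\Rm|(x_j,t_j)$. Then $|\Rm|\leq4Q_j$ on $[t_j/2,t_j]$. By the hypotheses, $x_j$ lies within distance $CQ_j^{-1/2}$ of $\origin$, where the injectivity radius is infinite. After rescaling by $Q_j$, a subsequence converges to a nonflat rotationally symmetric flow on $\R^{n+1}\times(-\infty,0]$ with $\phi_s\geq c$ and $|\Rm|\leq C/q$. In particular $A$ is bounded.

On the limit put $\psi=(1+q-t)^\alpha$, where $0<\alpha<1$ and $\alpha(m+1)<2mc^2$. By \eqref{eq:z},
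\[
q\LL\psi\geq-\alpha(m+1)\psi>-2mz\psi .
\]
The function $|A|/\psi$ vanishes at $\origin$ and tends to zero as $q-t\to\infty$. By \eqref{eq:A} and the last inequality it has no positive maximum. Thus $A\equiv0$, and $L_s=-2\phi_sA/\phi^3=0$. Since $|L|\leq C/q$ and $q$ is unbounded, the limit is flat, a contradiction.
\end{proof}

\subsection{The Bryant soliton.} This is the complete rotationally symmetric steady gradient soliton on $\R^{n+1}$ with positive curvature, unique up to scaling \cite{bryant}. Its scalar curvature is largest at $\origin$. Its radius $\phi$ is strictly increasing and unbounded, $z,B\to0$ at infinity, and $p$ is a function of $q$ alone. Points approach $\origin$ with speed $(R(\origin)-R)^{1/2}$, so $q_t=-p\,(R(\origin)-R)^{1/2}$. Comparing with \eqref{eq:q} we get
\begin{equation}\label{bryantslope}
p\,\sqrt{R(\origin)}\to m\qquad\text{as }q\to\infty .
\end{equation}

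\begin{theorem}[Brendle \cite{brendle} for $n=2$, Li and Zhang \cite{LZ} for $n\geq3$]\label{classification}
Let $g(t)$, $t\leq0$, be a complete, nonflat, rotationally symmetric Ricci flow on $\R^{n+1}$ with bounded nonnegative curvature operator, which is $\kappa$-noncollapsed on all scales. Then it is the Bryant soliton up to scaling.
\end{theorem}
The noncollapsing assumption holds for every complete rotationally symmetric metric on $\R^{n+1}$ \cite[Section 2.2]{BHZ}.

\section{The maximal time of existence}\label{sec:time}
\begin{proof}[Proof of Theorem \ref{main}(i) and Theorem \ref{immortal}]
By Lemma \ref{infinity}, $mT\leq r^2$. Suppose that $mT<r^2$, so that $T<\infty$. By Lemma \ref{basic} and \eqref{eq:q}, $\log(1+q)$ is Lipschitz in $t$, uniformly in $x$. By Lemma \ref{infinity}, $\lim_{x\to\infty}q(x,t)$ has a positive lower bound on $[0,T)$. Choosing first a time close to $T$ and then $x_1$ large, we obtain $q\geq c$ on $\{x\geq x_1\}\times[0,T)$.

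The curvature is therefore bounded on this set, and by Shi's local estimates the flow extends smoothly to $t=T$ on $\{x>x_1\}$. The strong maximum principle gives $\phi_s>0$ there at time $T$. Hence $\phi_s(x_1+1,t)\geq c$ on $[T/2,T)$. By \eqref{eq:phis}, $\phi_s$ increases at any spatial minimum where $0<\phi_s<1$. So, after decreasing $c$, we have $\phi_s\geq c$ on $\{x\leq x_1+1\}\times[T/2,T)$. Lemma \ref{regularity} now bounds the curvature up to time $T$, which contradicts maximality.
\end{proof}

From now on $r<\infty$. We set
\[
\tau=T-t,\qquad u=m\tau-q .
\]
Then $u$ is positive and strictly decreasing in $s$ for $t>0$, it tends to zero at infinity, and $u_s=-p$. Lemma \ref{basic} gives, on all of $[0,T)$,
\begin{equation}\label{global}
q\leq m\tau,\qquad q|\Rm|+|q_t|+|p_s|\leq C,\qquad p^2\leq C\min\{q,u\}.
\end{equation}
Here $p_s=2(B+z)$, and $p^2\leq Cu$ follows from $u\geq0$ and $|u_{ss}|\leq C$.

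\section{Blow-up at the origin}\label{sec:tip}
\subsection{The size of the tip.} We first show that $\phi$ becomes concave in a quantitative way.

\begin{lemma}\label{pinching}
There are $\delta=\delta(n)>0$ and a function $e(t)\geq0$, with $e(t)\to0$ as $t\nearrow T$, such that $B\leq-\delta z(1-z)+e(t)$.
\end{lemma}
\begin{proof}
Let $F=z(1-z)$ and $Z=B+\delta F$. From \eqref{eq:z}, \eqref{eq:A} and $qz_s^2=4zB^2$ we get
\[
q\LL Z=-2B^2-4(n-2)zB-mF+\delta\big\{(1-2z)(-2B^2+4zB+mF)+8zB^2\big\}.
\]
For $t$ close to $T$ we have $z\leq2$ and $F\geq-Cq$. At a point where $Z>0$, the negative part of $B$ satisfies $B_-\leq\delta F_+$. Moreover $4z(1-2z)B\leq4F_+B_++24B_-$. Hence, if $\delta(n)$ is small, at such a point
\[
q\LL Z\leq-B^2-F_++Cq\leq-\tfrac12Z^2+Cq .
\]
Now $Z$ vanishes at $\origin$ and, by Lemma \ref{infinity}, at infinity. Since $q\leq m\tau$, the function $e(t)=\sup Z(\cdot,t)$ satisfies $e'\leq-e^2/(2m\tau)+C$ in the barrier sense wherever it is positive. As $1/\tau$ is not integrable, $e(t)\to0$.
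\end{proof}

Regard $z$ as a function of $(q,t)$, so that $qz_q=B$. For $t$ close to $T$, Lemma \ref{pinching} gives $z_q<0$ wherever $z=1/2$. There is thus exactly one hypersphere on which $z=1/2$. Its radius $\rho(t)$ is smooth in $t$, satisfies $\rho^2\leq m\tau$, and $z>1/2$ inside it. Given $z_0\in(0,1/2)$, for $t$ close to $T$ we have $qz_q\leq-\delta z_0/4$ wherever $z_0\leq z\leq1/2$. Hence there is $N_0(z_0)$ such that, for $t$ close to $T$,
\begin{equation}\label{neck}
z\leq z_0\qquad\text{wherever }q\geq N_0(z_0)\,\rho(t)^2 .
\end{equation}

Fix any sequence $t_j\nearrow T$. Let $g_j(t)=\rho(t_j)^{-2}g(t_j+\rho(t_j)^2t)$, and let $\rho_j(t)$ be the corresponding rescaled radius.

\begin{lemma}\label{noshrink}
For each $N>0$ we have $\liminf_{j\to\infty}\inf_{[-N,0]}\rho_j>0$.
\end{lemma}
\begin{proof}
All quantities refer to $g_j$. Let $x_j$ be a point with $q(x_j,0)=1$, so that $z(x_j,0)=1/2$. By \eqref{eq:q} and Lemmas \ref{basic} and \ref{pinching}, $-C\leq q_t\leq o(1)$ on $[-N,0]$. Thus $1/2\leq q(x_j,t)\leq C(N)$ there, for large $j$.

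Suppose that $\rho_j(t_j')\to0$ along a subsequence, with $t_j'\in[-N,0]$. By \eqref{neck}, at time $t_j'$ we have $z\to0$ uniformly on $\{q\geq1/4\}$. So $q$ is asymptotically constant on balls of any fixed radius around $x_j$. Since $|q_t|\leq C$ and $|\Rm|\leq C/q$, the curvature on these balls is uniformly bounded for $|t-t_j'|\leq\theta$, $t\leq0$, with $\theta>0$ fixed. A subsequence based at $x_j$ therefore converges to a complete flow of bounded curvature, which is a round cylinder at time $\lim t_j'$. By uniqueness \cite{uniqueness} it remains one.

We may now repeat the argument from the times $\min\{t_j'+\theta,0\}$. After finitely many steps we find $z(x_j,0)\to0$, a contradiction.
\end{proof}

\subsection{Convergence to the Bryant soliton.}
\begin{proof}[Proof of Theorem \ref{main}(ii)]
By Lemma \ref{noshrink}, Lemma \ref{regularity} and \eqref{global}, the flows $g_j$ have uniformly bounded curvature on each interval $[-N,0]$. A subsequence based at $\origin$ converges to a complete rotationally symmetric ancient flow on $\R^{n+1}$. The limit is nonflat, since $z=1/2$ at $(q,t)=(1,0)$. It satisfies $z\leq1$ and $B\leq0$, by Lemmas \ref{basic} and \ref{pinching}. So its curvature operator is nonnegative, and it is bounded by Hamilton's Harnack inequality \cite{harnack}.

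By Theorem \ref{classification} the limit is the Bryant soliton, at the scale fixed by $\rho=1$. This does not depend on the sequence, so the whole family converges, and $R(\origin,t)\rho(t)^2$ has a positive limit. Finally, $|\Rm|\leq C/(N\rho^2)$ where $q\geq N\rho^2$, and on the soliton $R$ is largest at $\origin$. Hence $\sup R\sim R(\origin,\cdot)$.
\end{proof}

We record two further consequences. The quantity $(\rho^2)'=-z_t/z_q$ is scale invariant and vanishes on the soliton, and $z>0$ on the soliton. Therefore, as $t\nearrow T$,
\begin{equation}\label{steady}
(\rho^2)'\to0,\qquad\text{and}\qquad z\geq c(N)>0\ \text{ wherever }q\leq N\rho^2 .
\end{equation}

\section{The blow-up rate}\label{sec:rate}
\subsection{The heat equation on the line.} Let $G_t$ be the heat kernel on $\R$, and let $H=G_t*H_0$ with $0\leq H_0\leq M$ and $H_0\not\equiv0$. The formula for $G_t$ shows that $\sqrt t\,H$ is nondecreasing in $t$, and that $\log H+y^2/4t$ is convex in $y$. Comparing the values at $y$ and $y+2tH_y/H$ then gives Hamilton's estimate \cite{heat}
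\begin{equation}\label{hamilton}
tH_y^2\leq H^2\log(M/H).
\end{equation}

Put $U_0(y)=r^2-\phi_0(y)^2$ for $y\geq0$ and $U_0=r^2$ for $y\leq0$. The function $f_0=-U_0'$ is nonnegative, bounded and Lipschitz. Let
\[
U=G_t*U_0,\qquad f=G_t*f_0=-U_y>0 .
\]
Equation \eqref{defX} says that $U(X(t),t)=m\tau$. So $X$ is well defined and smooth, and $X(t)\to\infty$ as $t\nearrow T$. Set $\lambda(t)=f(X(t),t)$, which tends to zero. We have $\dot X=(m-f_y)/f$, and $f_y(X(t),t)\to0$ by \eqref{hamilton}. Hence $\dot X\sim m/\lambda$, and Theorem \ref{main}(iii) is equivalent to
\begin{equation}\label{goal}
\lambda(t)\sqrt{R(\origin,t)}\to m\qquad\text{as }t\nearrow T.
\end{equation}
We shall also regard the slope as a function of the level, by setting $P(U(y,t),t)=f(y,t)$. Then
\begin{equation}\label{P}
|\partial_UP^2|=2|f_y|\leq C,\qquad\partial_t\log P=(\log f)_{yy}\geq-\frac1{2t}.
\end{equation}

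\begin{lemma}\label{gaussian}
If $-s^2/(4\log U_0(s))\to b\in[0,\infty)$, then $\dot X^2\sim(T+b)/(\tau^2|\log\tau|)$.
\end{lemma}
\begin{proof}
If $b'>b$, then $U_0\leq Ce^{-s^2/4b'}$ for $s\geq0$. If $0<b'<b$, then $U_0\geq ce^{-s^2/4b'}$. In every case $U_0=r^2$ for $s\leq0$. Convolving with $G_t$, we find that
\[
\log U(y,t)=-\frac{y^2}{4(b+t)}+o(y^2)\qquad\text{as }y\to\infty,
\]
uniformly for $t\in[T/2,T]$. Since $\log U+y^2/4t$ is convex, this expansion can be differentiated, and $f/U\sim y/(2(b+t))$. At $y=X(t)$ we obtain $\lambda^2\sim m^2\tau^2|\log\tau|/(b+T)$.
\end{proof}

\subsection{Comparison with the heat equation.}\label{sub:comparison}
Until Section \ref{sub:end} we assume that $\phi_0<r$ everywhere. Fix $t_0$ close to $T$ and write
\begin{gather*}
y_0=X(t_0),\qquad\lambda=\lambda(t_0),\qquad\Lambda=\log(1/\lambda),\qquad\sigma=t_0-t,\\
u_*=m(T-t_0),\qquad w=u-u_*=m\sigma-q,\qquad V=U-u_* .
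\end{gather*}
Constants are independent of $t_0$, and $o(\cdot)$ refers to the limit $t_0\nearrow T$.

We begin by choosing an arclength coordinate adapted to the level $w=0$. For $0<t<t_0$ let $s_*(t)$ be the unique zero of $w(\cdot,t)$, and put
\[
I=\frac n4\int_{s_*}^s\frac{p^2}{q^2}\,ds=\frac n4\int_{m\sigma}^q\frac p{q^2}\,dq .
\]
Since $p\leq C\sqrt q$, we have $|I|\leq C(q^{-1/2}+\sigma^{-1/2})$. Where $w\leq\sigma$ we have $q\geq\sigma$, and so
\begin{equation}\label{I}
|I|\leq C\min\{\sigma^{-1/2},|w|\sigma^{-3/2}\}\leq C|w|^{1/4}\sigma^{-3/4}.
\end{equation}
By \eqref{eq:q}, the functions $s_t$ and $np/2q+I$ have the same $s$-derivative $n\phi_{ss}/\phi$. Their difference is bounded on compact time intervals. We can thus choose $a(t)$, with $a(0)=0$, so that $y=s+a(t)$ satisfies $y_t=np/2q+I$. In the coordinates $(y,t)$, equation \eqref{eq:q} becomes
\begin{equation}\label{eq:w}
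w_t=w_{yy}+\frac{p^2}q+Ip,\qquad p=-w_y .
\end{equation}

Next we cut off the tip, where $w=m\sigma\geq2\sigma$. Define a concave $C^2$ function $\chi$ by $\chi(\vartheta)=\vartheta$ for $\vartheta\leq1/2$, by $\chi'=(1-(2\vartheta-1)^2)^4$ on $[1/2,1]$, and by $\chi'=0$ for $\vartheta\geq1$. Then $|\chi''|\leq16(\chi')^{3/4}$, and $\Xi=\chi-\vartheta\chi'$ is nondecreasing. Extend $w$ by $m\sigma$ to $y\leq a(t)$, and set
\[
\hat w=\sigma\chi(w/\sigma),\qquad\hat V=\sigma\chi(V/\sigma),\qquad J=|\hat w|+|\hat w_y| .
\]
The function $\hat w$ does not depend on $y$ near the tip, so it is of class $C^{2,1}$ on $\R\times(0,t_0)$. It coincides with $\hat V$ at $t=0$.

\begin{lemma}\label{errors}
For $0<t\leq t_0-\lambda^2$,
\begin{align*}
|\hat w_t-\hat w_{yy}+\Xi(w/\sigma)|&\leq C\sigma^{-7/8}J^{5/4},\\
|\hat V_t-\hat V_{yy}+\Xi(V/\sigma)|&\leq C\sigma^{-7/8}f^{5/4}.
\end{align*}
\end{lemma}
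\begin{proof}
By \eqref{eq:w}, the first expression equals $\chi'\,(p^2/q+Ip)-\chi''p^2/\sigma$. It vanishes where $w\geq\sigma$. Elsewhere $q\geq\sigma$, $|w|\leq2J$ and $\chi'p\leq J$, so \eqref{I} gives $\chi'|I|p\leq CJ^{5/4}\sigma^{-3/4}$. Where $w\leq\sigma/2$ we have $p\leq J$ and $\chi''=0$, and
\[
p^2/q\leq Cp^{5/4}q^{-5/8}\leq CJ^{5/4}\sigma^{-5/8}.
\]
Where $\sigma/2\leq w\leq\sigma$ we have $J\geq\sigma/2$ and $p\leq C\sqrt\sigma$, so
\[
\chi'p^2/q+|\chi''|p^2/\sigma\leq CJ\sigma^{-1/2}+CJ^{3/4}\sigma^{-3/8}\leq CJ^{5/4}\sigma^{-7/8}.
\]

The second expression equals $-\chi''f^2/\sigma$, which vanishes unless $0\leq V\leq\sigma$. It suffices to show that $f^2\leq C\sigma$ at such points. This is clear if $t\leq t_0/2$. Otherwise \eqref{P} gives $f^2\leq P(u_*,t)^2+C\sigma\leq2\lambda^2+C\sigma\leq C\sigma$.
\end{proof}

Near $(y_0,t_0)$, estimate \eqref{hamilton} allows $f$ to vary on the length scale $\Lambda^{-1/2}$. We therefore need to locate the level sets of $w$ up to an error $o(\Lambda^{-1/2})$.

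\begin{proposition}\label{C0}
Let $\mathcal B=\{|y-y_0|\leq\Lambda^{-1/2},\ 0\leq\sigma\leq\Lambda^{-1}\}$. Then $f\leq C\lambda$ on $\mathcal B$, and
\[
\sup_{\mathcal B\cap\{\sigma\geq\lambda^2\}}|\hat w-\hat V|=o(\lambda\Lambda^{-1/2}).
\]
\end{proposition}
\begin{proof}
Fix $\varepsilon\in(0,1)$. We choose $\delta=\delta(\varepsilon)>0$ in Step 3. In this proof $C$ does not depend on $\varepsilon$ or $\delta$.

\emph{Step 1. There is $y_1=y_1(\delta)$ such that $J+f\leq C\sqrt\delta$ for $y\geq y_1$, whenever $u_*\leq\delta/2$.} By \eqref{global} and $f^2\leq CU$, it is enough to arrange that $u\leq\delta$ and $U\leq\delta$ for $y\geq y_1$. This is clear for $U$, and it is automatic for $u$ when $m\tau\leq\delta$. For the earlier times, Lemma \ref{infinity} provides $x_\delta$ with $u(x_\delta,t)\leq\delta/2$. At these times $q(x_\delta,t)\geq\delta/2$ and $m\sigma\geq\delta/2$, so $|y_t(x_\delta,t)|\leq C\delta^{-1/2}$. Thus $y(x_\delta,t)$ is bounded independently of $t_0$, and the claim follows because $u$ is monotone.

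\emph{Step 2. The barrier.} Let $h$ and $H$ solve the heat equation with initial values
\[
h_0=4r^2\min\{1,(y_1+1-y)_+\},\qquad H_0=\lambda+f_0+|U_0-u_*|+\mathbf 1_{\{y\leq y_1+1\}} .
\]
Then $h\geq2r^2$ for $y\leq y_1$, and
\[
\lambda+f+|V|+h+|h_y|\leq CH .
\]
Choose $M$, depending only on $g_0$, so that $\ell=\log(M/H)\geq3$. Put $\Psi(H)=H\ell^{-1/2}$, which is increasing in $H$. By \eqref{hamilton},
\[
|\partial_y\Psi(H)|\leq\frac{2H}{\sqrt t},\qquad\Psi''(H)H_y^2\leq\Big(\frac12+\frac3{4\ell}\Big)\frac{\Psi(H)}t\leq\frac{3\Psi(H)}{4t}.
\]
The function $\omega(t)=t^{3/4}\int_0^t\theta^{-3/4}(t_0-\theta)^{-7/8}d\theta$ satisfies $\omega\leq Ct$ and $\omega'-3\omega/4t=\sigma^{-7/8}$. Therefore $E=\varepsilon\,\omega\,\Psi(H)+h$ obeys
\begin{equation}\label{E}
E_t-E_{yy}\geq\varepsilon\sigma^{-7/8}\Psi(H),\qquad E+|E_y|\leq CH .
\end{equation}

\emph{Step 3. If $\delta$ is small, then $D=\hat w-\hat V$ satisfies $|D|\leq E$ for $t\leq t_0-\lambda^2$.} We know that $D=0$ at $t=0$, that $|D|\leq u_*+\sigma\leq r^2$, and that $D\to0$ uniformly as $y\to+\infty$. If the claim fails, then for some $\varepsilon'\in(0,\lambda)$ there is a first point at which $\pm D=E+\varepsilon'$. At this point $t>0$, $y>y_1$ and $\pm D_y=E_y$. Hence
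\[
J\leq|V|+f+E+|E_y|+\varepsilon'\leq CH .
\]
Moreover $\pm(w-V)>0$, so $\pm(\Xi(w/\sigma)-\Xi(V/\sigma))\geq0$. By \eqref{E}, Lemma \ref{errors} and Step 1,
\[
\varepsilon\Psi(H)\leq\pm\sigma^{7/8}(D_t-D_{yy})\leq C\min\{H,\sqrt\delta\}^{5/4}\leq C\delta^{1/16}H^{9/8}\leq C\delta^{1/16}\Psi(H).
\]
This is impossible once $C\delta^{1/16}<\varepsilon$.

\emph{Step 4. The size of $E$ on $\mathcal B$.} Since $\phi_0<r$, the function $f_0$ has positive mass to the right of $y_1+3$. For $t_0$ close to $T$ it follows that $\lambda\geq c_\delta\,e^{-(y_0-y_1-3)^2/4t_0}$, and in particular $\Lambda\leq Cy_0^2$. On $\mathcal B$ we then have
\[
G_t*\mathbf 1_{\{y\leq y_1+1\}}\leq e^{-(y_0-y_1-2)^2/4t_0}\leq C_\delta\,e^{-y_0/2T}\lambda=o(\lambda\Lambda^{-1/2}).
\]
The same bound holds for $h$.

Next, $u_*$ is the mean of $U_0$ for the measure $G_{t_0}(y_0-\eta)\,d\eta$. Fubini's theorem and the Gaussian tail bound give
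\begin{align*}
\int G_{t_0}(y_0-\eta)|U_0(\eta)-u_*|\,d\eta&\leq2\int G_{t_0}(y_0-\eta)|U_0(\eta)-U_0(y_0)|\,d\eta\\
&\leq\int f_0(\eta)e^{-(y_0-\eta)^2/4t_0}d\eta=\sqrt{4\pi t_0}\,\lambda .
\end{align*}
Thus $H(y_0,t_0)\leq C\lambda$ for $t_0$ close to $T$. By \eqref{hamilton}, $\sqrt\ell$ is Lipschitz in $y$ with constant $1/(2\sqrt t)$, and $\sqrt tH$ is nondecreasing in $t$. So $f\leq H\leq C\lambda$ on $\mathcal B$. We conclude that $E\leq(C\varepsilon+o(1))\lambda\Lambda^{-1/2}$ on $\mathcal B$, and $\varepsilon$ was arbitrary.
\end{proof}

\subsection{Comparison of the slopes.}
\begin{proposition}\label{C1}
There is $\sigma_0=\sigma_0(t_0)\to0$, with $\lambda^2=o(\sigma_0)$, such that at time $t_0-\sigma_0$ the function $w$ takes every value in $[-\sigma_0/10,\sigma_0/10]$, and $p=(1+o(1))\lambda$ uniformly where $|w|\leq\sigma_0/10$.
\end{proposition}
\begin{proof}
Bound the supremum in Proposition \ref{C0} by $\varepsilon_0\lambda\Lambda^{-1/2}$, where $\varepsilon_0\to0$ and $\varepsilon_0\geq1/\Lambda$. Set
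\[
d=\sqrt{\varepsilon_0/\Lambda},\qquad\sigma_0=4\lambda d,\qquad\mathcal B'=\{|y-y_0|\leq d,\ \sigma_0\leq\sigma\leq\sigma_0+d^2\}.
\]
Since $d\geq1/\Lambda$, we have $\lambda^2=o(\sigma_0)$ and $\sigma_0\leq d^2$. Interior estimates for the heat equation on $\mathcal B$ give $|V_t|=|V_{yy}|=|f_y|\leq C\lambda\sqrt\Lambda$ on the concentric box of half the size. As $d\sqrt\Lambda\to0$, it follows that $V=-\lambda(y-y_0)+o(\lambda d)$ on $\mathcal B'$. Also $|\hat w-\hat V|=o(\lambda d)$ there. Hence $\hat V=V$ and $\hat w=w$ on $\mathcal B'$, because both are less than $\sigma/2$.

Introduce the variables $\bar y=(y-y_0)/d$ and $\bar t=(\sigma_0-\sigma)/d^2$. On $[-1,1]\times[-1,0]$ the function $\zeta=w/(\lambda d)+\bar y$ satisfies $\|\zeta\|_\infty=o(1)$ and $\zeta_{\bar y}=1-p/\lambda$. In particular the zero of $w$ lies in $\{|\bar y|\leq1/2\}$. On $\mathcal B'$ we have $q\geq4\lambda d$ and $|w|\leq2\lambda d$. So \eqref{eq:w} and the definition of $I$ give
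\begin{equation}\label{zeta}
|\zeta_{\bar t}-\zeta_{\bar y\bar y}|\leq C\big(1+\sup|\zeta_{\bar y}|^2\big),
\end{equation}
where the supremum is taken at the same time, between $\bar y$ and the zero of $w$.

Let $\varpi=\min\{1-|\bar y|,\sqrt{1+\bar t}\,\}$, and let $S$ be the maximum of $\varpi|\zeta_{\bar y}|$. Suppose that $S>0$ is attained at a point where $\varpi=\varpi_0$. On the backward parabolic cylinder of radius $\varrho\leq\varpi_0/2$ around this point, the right side of \eqref{zeta} is at most $C(1+S^2)/\varpi_0^2$. The interior gradient estimate for the inhomogeneous heat equation gives
\[
S\leq C\frac{\varpi_0}\varrho\|\zeta\|_\infty+C\frac\varrho{\varpi_0}(1+S^2).
\]
Taking $\varrho=\|\zeta\|_\infty^{1/2}\varpi_0/(1+S)$, we obtain $S\leq C\|\zeta\|_\infty^{1/2}(1+S)$, and so $S=o(1)$. Thus $p=(1+o(1))\lambda$ for $\bar t=0$ and $|\bar y|\leq1/2$. On this interval $w$ takes all values with $|w|\leq\frac25\lambda d=\sigma_0/10$.
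\end{proof}

\subsection{Reaching the tip.}\label{sub:tip}
We now regard $p$ as a function of $(w,t)$. By \eqref{eq:w}, its time derivative at fixed $w$ is $p_{yy}-p_y^2/p-p\,(p/q+I)_y$. This gives the local equation
\begin{equation}\label{eq:p}
p_t=p^2\Big(p_{ww}+\frac{p_w}q+\frac{4-n}4\,\frac p{q^2}\Big),\qquad q=m\sigma-w .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(iii) when $\phi_0<r$]
Fix $\varepsilon\in(0,1/4)$ and a large number $N$. Let $\rho_0=\rho(t_0)$ and $\sigma_1=N\max\{\lambda^2,\rho_0^2\}$. At the point where $w=0$ and $\sigma=\sigma_0$, Proposition \ref{C1} gives $z=p^2/(4m\sigma_0)=o(1)$. By \eqref{steady}, it follows first that $\rho(t_0-\sigma_0)^2=o(\sigma_0)$ and then that $\rho_0^2=o(\sigma_0)$. So $\sigma_1<\sigma_0$ for $t_0$ close to $T$. Consider the region
\[
\Omega=\{\sigma_1\leq\sigma\leq\sigma_0,\ |w|\leq\sigma/10\}.
\]
On $\Omega$ we have $\sigma\leq q\leq(m+1)\sigma$, and $\rho(t)^2\leq2\sigma/N$ by \eqref{steady}. In view of \eqref{neck}, we can make $z$ as small as we like on $\Omega$ by taking $N$ large.

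For $c\in(0,1)$ define
\[
p^\pm=\lambda\pm\Big(\varepsilon\lambda+\frac{\lambda^2}{\sqrt\sigma}+c\,\frac{w^2}{\sigma^{3/2}}\Big).
\]
Write $\mu=\lambda/\sqrt\sigma\leq N^{-1/2}$ and $\vartheta=w/\sigma$. Then
\[
\pm p^\pm_t=\sigma^{-1/2}\big(\tfrac12\mu^2+\tfrac32c\,\vartheta^2\big),\qquad|p^\pm|\leq\sqrt\sigma\,(3\mu+c\,\vartheta^2).
\]
The right side of \eqref{eq:p}, evaluated on $p^\pm$, has absolute value at most
\[
C(n)(c+\mu)\,\sigma^{-1/2}(\mu^2+c^2\vartheta^2).
\]
Fix $c=c(n)$ small. For large $N$, $p^+$ is then a strict supersolution and $p^-$ a strict subsolution. On the lateral boundary of $\Omega$, again for large $N$,
\[
p^-<0<p=2\sqrt{zq}<c\sqrt\sigma/100\leq p^+ .
\]
At $\sigma=\sigma_0$ we have $p^-<p<p^+$ by Proposition \ref{C1}. There can be no first point of contact, so these inequalities hold throughout $\Omega$. At the point where $w=0$ and $\sigma=\sigma_1$ we obtain
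\begin{equation}\label{final}
|p/\lambda-1|\leq\varepsilon+N^{-1/2},\qquad q=m\sigma_1\geq mN\rho_0^2 .
\end{equation}

We claim that $\sigma_1/\rho_0^2$ stays bounded as $t_0\nearrow T$. If $\lambda\leq\rho_0$, it equals $N$. Otherwise $\sigma_1=N\lambda^2$, and \eqref{final} gives $z\geq1/(16mN)$ at this point. By \eqref{neck} and \eqref{steady}, $m\sigma_1\leq C(N)(\rho_0^2+o(\sigma_1))$, which proves the claim.

The point in \eqref{final} thus stays in a compact part of the space-time rescaled at $(\origin,t_0)$. By Theorem \ref{main}(ii) and \eqref{bryantslope}, it satisfies
\[
\limsup_{t_0\nearrow T}\big|p\sqrt{R(\origin,t_0)}-m\big|\leq\varepsilon_N,
\]
where $\varepsilon_N\to0$ as $N\to\infty$. Combining this with \eqref{final}, and letting $N\to\infty$ and $\varepsilon\to0$, we obtain \eqref{goal}.
\end{proof}

\subsection{Cylindrical ends.}\label{sub:end}
Let $\Theta=G_t*\mathbf 1_{\{y<0\}}$, so that $\log\Theta(y,t)\sim-y^2/4t$ as $y\to\infty$.

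\begin{proof}[Proof of Theorem \ref{main}(iii) when $\phi_0=r$ for $s\geq s_0$]
Fix $t_1\in(0,T)$ and $s_1\in(0,s_0)$ with $U_0(s_1)>0$. On $\{s\geq s_1\}\times[0,t_1]$, the functions $p/q$ and
\[
s_t=s_t\big|_{s=s_1}+n\Big[\frac{\phi_s}\phi\Big]_{s_1}^s+n\int_{s_1}^s\frac{\phi_s^2}{\phi^2}\,ds
\]
are bounded. By \eqref{eq:q}, in the coordinates $(s,t)$ we thus have $|u_t-u_{ss}|\leq C|u_s|$. The maximum principle gives
\[
c\,\Theta(s-s_1+Ct,t)\leq u(s,t)\leq2r^2\,\Theta(s-s_0-Ct,t).
\]
Hence $\log u(s,t_1)\sim-s^2/4t_1$.

The metric $g(t_1)$ is admissible and has $\phi_s>0$. Its flow lasts for time $T-t_1$, and it satisfies the hypothesis of Lemma \ref{gaussian} with $b=t_1$. By the case already proved, $R(\origin,t)\sim T/(\tau^2|\log\tau|)$. Lemma \ref{gaussian}, applied to $g_0$ with $b=0$, shows that this is asymptotic to $\dot X^2$.
\end{proof}

\section{Standard solutions and explicit rates}\label{sec:cor}
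\begin{proof}[Proof of Corollaries \ref{lower} and \ref{standard}]
Estimate \eqref{hamilton}, applied to $U\leq r^2=mT$ at $y=X(t)$, gives $t\lambda^2\leq m^2\tau^2\log(T/\tau)$. Together with \eqref{goal} this proves the lower bound. If $s^{-2}\log U_0(s)\to-\infty$, then Lemma \ref{gaussian} with $b=0$ shows that the limit is $T$. This includes Corollary \ref{standard}.

Conversely, suppose that the limit is $T$. Then $\dot X^2\sim T/(\tau^2|\log\tau|)$, and $\dot X>0$ near $T$. Integrating, we get $X^2\sim4T|\log\tau|$, that is, $\log U(X,t)\sim-X^2/4T$. For $0<\alpha<1$, the monotonicity of $U_0$ gives
\[
U(X,t)\geq U_0(\alpha X)\,\Theta((1-\alpha)X,t).
\]
Therefore $\limsup_{s\to\infty}s^{-2}\log U_0(s)\leq-(2-\alpha)/(4T\alpha)$. Now let $\alpha\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{explicit}]
Part (i) follows from Lemma \ref{gaussian}. For (ii), note that $\lambda(t)=P(m\tau,t)$ and $\dot Y=m/P(m\tau,0)$. By \eqref{P} and \eqref{goal}, it suffices to show that $(\log f)_{yy}\to0$ as $y\to\infty$, uniformly in $t\in(0,T]$.

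Let $0<\varepsilon<1/4T$. Choose a bounded positive function $\tilde f_0$ on $\R$ which equals $f_0$ for large $y$ and satisfies $|(\log\tilde f_0)''|\leq\varepsilon$. For $\tilde f=G_t*\tilde f_0$ we have
\[
(\log\tilde f)_{yy}=\frac{\operatorname{Var}(\nu)}{4t^2}-\frac1{2t},
\]
where $\nu$ is the probability measure proportional to $\tilde f_0(\eta)e^{-(y-\eta)^2/4t}d\eta$. The second derivative of minus the logarithm of its density lies between $1/2t-\varepsilon$ and $1/2t+\varepsilon$. The Cram\'er--Rao inequality and the Brascamp--Lieb inequality \cite{BL} therefore give
\[
(1/2t+\varepsilon)^{-1}\leq\operatorname{Var}(\nu)\leq(1/2t-\varepsilon)^{-1}.
\]
Hence $|(\log\tilde f)_{yy}|\leq2\varepsilon$.

For large $y$, the difference $f-\tilde f$ and its first two derivatives are $O(e^{-y^2/5t})$. On the other hand $f\geq e^{-o(y^2)}$, because $\log f_0=o(y^2)$. Using \eqref{hamilton} to bound $\tilde f_y/\tilde f$, we get $(\log f)_{yy}-(\log\tilde f)_{yy}\to0$ uniformly in $t$. Since $\varepsilon$ was arbitrary, the proof is complete.
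\end{proof}

\begin{remark}
Let $F$ be any smooth function on $[0,1]$ with $F(0)=0$ and $F>0$ elsewhere. Choose an admissible metric with $U_0'=-F(U_0)$ for large $s$. Then $(\log f_0)''=(FF'')(U_0)\to0$, and Corollary \ref{explicit}(ii) gives
\[
R(\origin,t)\sim\frac{m^2}{F(m(T-t))^2}.
\]
As $F$ may vanish arbitrarily fast at $0$, there is no universal upper bound on the rate on $\R^{n+1}$, in contrast with the closed case \cite{BHZ}.
\end{remark}

\end{document}
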